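\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
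\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{A persistence theorem for Ginzburg--Landau defects\\ with an application to dislocations in\\ travelling hydroelastic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that nondegenerate, reversible defects of the planar Ginzburg--Landau equation, such as its vortex, survive a class of small perturbations which need not be local, variational or invariant under phase rotations. The linearised operator has the origin in its essential spectrum, and for a vortex the wave number at infinity is one of the unknowns.

The theorem is applied to the fully nonlinear equations for steady three-dimensional waves on deep water covered by a thin ice sheet. At every speed slightly greater than the minimum phase speed we obtain a wave train with a single dislocation: it approaches a Stokes wave in every horizontal direction, but one of its crests ends. We also obtain Stokes waves which carry a fully localised defect. These solutions do not decay and have no period in any direction, and they appear to be the first exact water waves of either kind.
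\end{abstract}

\section{Introduction}

\subsection{Defects in wave trains}

The Ginzburg--Landau equation
\begin{equation}\label{GL}
-\Delta A-A+|A|^2A=0,\qquad A:\R^2\to\C,
\end{equation}
has the plane-wave solutions $\rho\ee^{\ii\kappa X_1}$ with $\rho^2=1-\kappa^2$. It also has \emph{defects}, that is solutions which resemble a plane wave at infinity but not in a bounded core. The basic examples are the vortex and the vortex pair of Jones \& Roberts \cite{JR}.

Equation \eqref{GL} governs the envelope of small wave trains $\eps\re(A(\eps x)\ee^{\ii k_0x_1})$ in many anisotropic media. A vortex of $A$ then represents a \emph{dislocation}, a point at which one crest ends (Nye \& Berry \cite{NB}; see Bodenschatz, Pesch \& Kramer \cite{BPK} for the formal theory). The closest rigorous result is due to Haragus \& Scheel \cite{HS}, who constructed dislocations in a strip for an anisotropic Swift--Hohenberg equation by spatial dynamics. We know of no existence proof for an isolated dislocation in the whole plane when \eqref{GL} is only an approximation.

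There are two obstacles. The linearisation of \eqref{GL} at a defect has the origin in its essential spectrum, so that it cannot be inverted on arbitrary bounded errors. The error in the envelope approximation, on the other hand, does not decay, and the exact equation lacks the symmetry $A\mapsto\ee^{\ii\alpha}A$ which would normally be used to control it.

In this article we show that a weaker property suffices: \emph{the exact equation multiplies each plane wave by a real number}. This property follows from translation invariance and reversibility alone. Comparing $A$ at each point with its osculating plane wave, in the spirit of Whitham's modulation theory \cite{W}, one can split the error into a real multiple of $A$, which merely adjusts the amplitude, and a decaying remainder.

\subsubsection*{Function spaces}

Write $\jb{X}=(1+|X|^2)^{1/2}$, and let $L_j$ be the space of functions on $\R^2$ with finite norm $\|\jb{X}^jf\|_{L^4}$. We fix $j\in\{1,2\}$ and abbreviate $L_j$ to $L$. Let $\DD$ be the Banach algebra of \emph{real} functions with finite norm $\|f\|_\infty+\|\nabla f\|_L$; its elements have a limit $f(\infty)$ at infinity (Lemma \ref{basic}). For a real vector field $a$ we set
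$$\nabla_aA=\nabla A-\ii aA.$$
The reflections
$$(S_1A)(X)=\overline{A(-X_1,X_2)},\qquad (S_2A)(X)=A(X_1,-X_2)$$
are symmetries of \eqref{GL}. A function is called \emph{symmetric} if it is invariant under $S_1$ (when $j=1$) or under both $S_1$ and $S_2$ (when $j=2$). All spaces are regarded as real vector spaces, $C_\mathrm{b}$ consists of the bounded continuous functions, and $b(D)$ is the Fourier multiplier with symbol $b$.

\subsection{The main result}

Consider the equation
\begin{equation}\label{pert}
-\Delta A-A+|A|^2A=\RR(A).
\end{equation}
The first three hypotheses concern a solution $A_0$ of \eqref{GL} and the operator
$$\LL_0\varphi=-\Delta\varphi-\varphi+2|A_0|^2\varphi+A_0^2\bar\varphi.$$
\begin{itemize}
\item[(H1)] The solution $A_0$ is bounded and symmetric. There are a number $\kappa$ with $3\kappa^2<1$ and a vector field $a_0$ with components in $\DD$ such that, with $\rho^2=1-\kappa^2$,
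$$|a_0-\kappa e_1|+\big||A_0|^2-\rho^2\big|\lesssim\jb{X}^{-j},\qquad|\nabla_{a_0}A_0|\lesssim\jb{X}^{-j-1}.$$
\item[(H2)] If $j=1$, then $\kappa=0$ and the degree $d$ of $A_0$ on large circles is not zero.
\item[(H3)] Every symmetric solution of $\LL_0\varphi=0$ with $\jb{X}^{-1}\varphi\in L^2$ is a real multiple of $\partial_2A_0$ (and therefore vanishes if $j=2$).
\end{itemize}
The hypothesis on the perturbation involves two constants $M$ and $\delta$.
\begin{itemize}
\item[(H4)] The operator $\RR$ maps $\{A\in C_\mathrm{b}:\|A\|_\infty\leq M\}$ into $C_\mathrm{b}$, commutes with $S_1$ and $S_2$, and is continuous with respect to locally uniform convergence. Whenever
\begin{equation}\label{pair}
\|A\|_\infty+\|a\|_\DD+\|\nabla_aA\|_L\leq M,
\end{equation}
there is a decomposition $\RR(A)=hA+g$ with $\|h\|_\DD+\|g\|_L\leq\delta$.
\end{itemize}

The solution is sought in the form
\begin{equation}\label{ansatz}
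A=\ee^{\ii\theta}\big((1+\sigma)A_0+v\big).
\end{equation}
Let $\XX$ be the Banach space of triples $p=(\sigma,\theta,v)$ with $\sigma$, $\theta$ real, with $\sigma$, $\ii\theta$, $v$ symmetric, with $\nabla\theta(\infty)=0$ if $j=2$, and with finite norm
$$\|p\|=\|\sigma\|_\DD+\|\nabla^2\sigma\|_L+\|\nabla\theta\|_\DD+\|v\|_L+\|\nabla v\|_L+\|\nabla^2v\|_L.$$
In particular $\theta$ is odd in $X_1$.

\begin{remark}
The phase appears in the exponent of \eqref{ansatz} as in del Pino, Kowalczyk \& Musso \cite{dPKM}, and weighted spaces were used to invert the linearisation at a plane wave by Jaramillo \& Scheel \cite{JS}. For $j=1$ the function $\theta$ may grow linearly. The resulting change in the wave number compensates for the kernel element $\partial_2A_0$.
\end{remark}

\begin{theorem}\label{main}
Assume (H1)--(H3). There exist $M,C,\delta_0>0$ with the following property. If $\RR$ satisfies (H4) with this value of $M$ and some $\delta\leq\delta_0$, then \eqref{pert} has a solution of the form \eqref{ansatz} with $p\in\XX$ and $\|p\|\leq C\delta$.
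\end{theorem}

The proof is given in Section \ref{proof}.

\subsection{Hydroelastic waves}

Let $x=(x_1,x_2)$ be horizontal coordinates and $y$ the vertical coordinate. In the model of Plotnikov \& Toland \cite{PT}, a wave travelling with speed $c$ on deep water under an ice sheet $\{y=\eta(x)\}$ solves
\begin{alignat}{2}
&\Delta\phi=0,&&y<\eta,\label{g1}\\
&\nabla\phi\to0,&&y\to-\infty,\label{g2}\\
&\phi_y+c\eta_{x_1}-\nabla_x\phi\cdot\nabla\eta=0,&&y=\eta,\label{g3}\\
&-c\phi_{x_1}+\tfrac12|\nabla\phi|^2+\eta+U(\eta)=0,\qquad&&y=\eta.\label{g4}
\end{alignat}
Here $U(\eta)=\Delta_\Sigma H+\frac12H^3-2HK$, where $H=\dv(\nabla\eta/\sqrt{1+|\nabla\eta|^2})$, $K$ is the Gauss curvature of the sheet and $\Delta_\Sigma$ is its Laplace--Beltrami operator. These are the dimensionless equations studied by Ahmad, Groves \& Nilsson \cite{AGN} in the case of infinite depth. By a \emph{solution} we mean a classical solution with bounded $\eta$ and $\nabla\phi$. A \emph{Stokes wave} is a solution of the form $\eta=\eta_\star(kx_1)$ with $\eta_\star$ even, $2\pi$-periodic and not constant.

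The linearised problem has the symbol
$$m_c(\xi)=1+|\xi|^4-c^2\xi_1^2/|\xi|.$$
It is positive for $c<c_0$, while $m_{c_0}$ vanishes precisely at $\pm k_0e_1$, where $k_0=3^{-1/4}$ and $c_0^2=4/(3k_0)$. For $c>c_0$ it vanishes on a curve, and the doubly periodic waves of \cite{AGN} are generated by two pairs of wave vectors on that curve.

Three-dimensional steady water waves have mainly been constructed in two classes.
\begin{itemize}
\item[(i)] The first consists of waves which are periodic in at least one direction (Craig \& Nicholls \cite{CN}, Groves \& Haragus \cite{GH}). Recent advances include the multiplicity theory of Barbieri, Berti \& Mazzucchelli \cite{BBM} and the global branches of Hilder, To \& Wahl\'en \cite{HTW}.
\item[(ii)] The second consists of waves which decay in all directions. Such gravity--capillary waves bifurcate at the minimum phase speed from solutions of a focusing envelope equation (Buffoni, Groves \& Wahl\'en \cite{BGW}).
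\end{itemize}
The second mechanism is absent for \eqref{g1}--\eqref{g4}, whose envelope equation is defocusing (Guyenne \& P\u{a}r\u{a}u \cite{GP}, Milewski \& Wang \cite{MW}). It is therefore natural to ask which localised structures do bifurcate at $c_0$. In two dimensions dark solitary waves were computed by Milewski, Vanden-Broeck \& Wang \cite{MVW}. Our results show that in three dimensions there are point defects.

Introduce a small parameter $\eps>0$ by writing
\begin{equation}\label{scaling}
c^2=c_0^2+\frac{\eps^2}{k_0},\qquad X=\eps\Lambda x,\qquad\Lambda=\mathrm{diag}\Big(\frac1{\sqrt6\,k_0},\frac1{2k_0}\Big),\qquad b_0=\frac{\sqrt{33}}{k_0}.
\end{equation}
We say that a wave \emph{has envelope $A_0$} if
\begin{equation}\label{env}
\eta(x)=2b_0\eps\re\big(A_0(X)\ee^{\ii(k_0x_1+\theta(X))}\big)+O(\eps^2|\log\eps|)
\end{equation}
uniformly over $\R^2$, for a real function $\theta$ with $\|\nabla\theta\|_\infty=O(\eps|\log\eps|)$.

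\begin{theorem}\label{disloc}
For every sufficiently small $\eps>0$ equations \eqref{g1}--\eqref{g4} have a solution which is even in $x_1$ and whose envelope is the Ginzburg--Landau vortex. There are a Stokes wave $\eta_\star(kx_1)$ with the same speed and $k=k_0+O(\eps^2|\log\eps|)$, and a smooth function $\Psi$ from the exterior of a disc to $\R/2\pi\Z$, such that
$$\eta(x)=\eta_\star(\Psi(x))+O(|x|^{-1/2}),\qquad\nabla\Psi(x)=ke_1+O(|x|^{-1/2})$$
as $|x|\to\infty$ and
$$\oint_{|x|=R}\mathrm{d}\Psi=-2\pi$$
for all large $R$.
\end{theorem}

Choose one crest far to the left of the core and one far to its right. The last formula states that the number of crests between them changes by one as $x_2$ passes from large negative to large positive values. Reflection in $x_2$ yields a dislocation of the opposite sign.

\begin{theorem}\label{dark}
There exists $\kappa_0>0$ with the following property. Let $0<|\kappa|<\kappa_0$, let $\eps>0$ be sufficiently small (depending upon $\kappa$) and set $k=k_0+\eps\kappa/(\sqrt6\,k_0)$. Equations \eqref{g1}--\eqref{g4} have a solution which is even in $x_1$ and $x_2$, whose envelope is a Jones--Roberts vortex pair, and which satisfies
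$$\eta(x)=\eta_\star(kx_1)+O(|x|^{-1/2}),\qquad|x|\to\infty,$$
for a Stokes wave $\eta_\star(kx_1)$ with the same speed.
\end{theorem}

The envelopes are specified in Section \ref{selection}. Both have zeros, so that neither wave is a Stokes wave. Since its distant translates accumulate only at Stokes waves, neither is invariant under any non-zero translation.

\begin{remark}
These results are restricted to small amplitude and infinite depth. We do not prove uniqueness or stability, and we do not expect the decay rates to be optimal. Nor do we address the finite-amplitude solitary waves on a flat background which were computed in \cite{MW}.
\end{remark}

In Section \ref{hydro} we reduce \eqref{g1}--\eqref{g4} to one nonlocal equation and compare its nonlinearity with its values on plane waves; the slowly decaying flow at depth requires particular care. Theorem \ref{main} is applied in Section \ref{appl}.

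\section{Proof of the main result}\label{proof}

We begin with some facts about the spaces $L_j$. A \emph{Mikhlin symbol} is a function $b$ with $|\partial^\alpha b(\zeta)|\leq C_\alpha|\zeta|^{-|\alpha|}$ for all $\alpha$.

\begin{lemma}\label{basic}\hspace{1cm}
\begin{itemize}
\item[(i)] If $\nabla f\in L_j$, then $f$ has a limit at infinity and
$$\|\jb{X}^{j-1/2}(f-f(\infty))\|_\infty+\|f-f(\infty)\|_{L_{j-1}}\lesssim\|\nabla f\|_{L_j}.$$
If also $f\in L_j$, then $f=O(\jb{X}^{-j})$.
\item[(ii)] Let $b$ be a Mikhlin symbol. The operator $b(D)$ is bounded on $L_1$, and it is bounded in the norm of $L_2$ on functions with zero mean, in particular on gradients. If $|\partial^\alpha b|\leq C_\alpha\jb{\zeta}^{-|\alpha|}$, it is bounded on all of $L_2$. The bounds depend only upon the constants $C_\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $t_l$ be the $L_j$-norm of $\nabla f$ on $\{2^l\leq\jb{X}\leq2^{l+1}\}$. By Morrey's inequality the oscillation of $f$ on this set is $O(2^{l(1/2-j)}t_l)$. Summing outwards gives the first estimate, and Young's inequality for sequences gives the second. The last statement is Sobolev's inequality on unit discs.

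(ii) The result for $L_1$ is the weighted Mikhlin theorem \cite{KW}, since $\jb{X}^4$ is an $A_4$ weight. The formula
$$X_l\,b(D)f=b(D)(X_lf)+\ii(\partial_lb)(D)f$$
then proves the statement for smooth symbols. Summing Poincar\'e's inequality over the same annuli, starting from the centre, one finds that
$$\|\jb{X}^{-2}(\varphi-\varphi_0)\|_{L^{4/3}}\lesssim\|\jb{X}^{-1}\nabla\varphi\|_{L^{4/3}},$$
where $\varphi_0$ is the mean of $\varphi$ over the unit disc. By duality, each $f\in L_2$ with zero mean can be written as $\dv F$ with $\|F\|_{L_1}\lesssim\|f\|_{L_2}$. The above formula again applies, because $\zeta\,\partial_lb$ is a Mikhlin symbol. Gradients in $L_2\subset L^1$ have zero mean by (i).
\end{proof}

Let $\YY$ be the space of symmetric functions in $A_0\DD+L$, with the usual norm on a sum of Banach spaces. Substituting \eqref{ansatz} into \eqref{pert} gives
\begin{equation}\label{Feq}
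\FF(p)=\ee^{-\ii\theta}\RR(A),\qquad\FF(p):=-(\nabla+\ii\nabla\theta)^2B-B+|B|^2B,
\end{equation}
where $B=(1+\sigma)A_0+v$.

\begin{proposition}\label{poly}
The mapping $\FF:\XX\to\YY$ is a bounded polynomial with $\FF(0)=0$. Its derivative at the origin is $\LL p=\LL_0(A_0(\sigma+\ii\theta)+v)$, that is
\begin{align}
\LL p={}&A_0\big(-\Delta\sigma+2|A_0|^2\sigma+2a_0\cdot\nabla\theta\big)-\ii A_0\big(\Delta\theta+2a_0\cdot\nabla\sigma\big)\nonumber\\
&-2\nabla_{a_0}A_0\cdot\nabla(\sigma+\ii\theta)+\LL_0v.\label{Lform}
\end{align}
\end{proposition}

\begin{proof}
Using \eqref{GL} and $\nabla A_0=\ii a_0A_0+\nabla_{a_0}A_0$, one finds that $\FF(p)$ equals
$$A_0(1+\sigma)\big(|\nabla\theta|^2+2a_0\cdot\nabla\theta+(2\sigma+\sigma^2)|A_0|^2\big)$$
plus a sum of products. Each product contains one of the factors $\nabla\sigma$, $\Delta\sigma$, $\Delta\theta$, $\nabla_{a_0}A_0$, $v$, $\bar v$, $\nabla v$, $\Delta v$, which lie in $L$, and its other factors are bounded. The displayed term lies in $A_0\DD$, since $\nabla|A_0|^2=2\re(\bar A_0\nabla_{a_0}A_0)\in L$. The linear terms are those in \eqref{Lform}.
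\end{proof}

The next step is to invert $\LL$ up to a compact error. Fix a smooth radial function $\tau$ which vanishes on a disc outside which $|A_0|\geq\frac12$ and equals $1$ outside a larger disc.

\begin{lemma}\label{param}
There is a bounded operator $P:\YY\to\XX$ such that $\KK=\LL P-I$ is compact on $\YY$. If $j=2$, then $\|\KK f\|_\YY\lesssim\|f\|_{L_1}$ for all symmetric $f\in L_2$.
\end{lemma}

\begin{proof}
For $f\in\YY$ write $\tau f/A_0=g+\ii g'$ with real $g\in\DD+L$ and $g'\in L$, and set $G=(1-\Delta)^{-1}g$. Then $G$ is bounded and $\nabla G$, $\nabla^2G$, $g'$ lie in $L$. They have zero mean if $j=2$, since $g'$ is odd in $X_1$.

We solve the far-field system
$$(2\rho^2-\Delta)\sigma+2\kappa\partial_1\theta=g,\qquad-\Delta\theta-2\kappa\partial_1\sigma=g'.$$
Its determinant is
$$\Theta(\zeta)=|\zeta|^2(2\rho^2+|\zeta|^2)-4\kappa^2\zeta_1^2\geq|\zeta|^2(2-6\kappa^2+|\zeta|^2),$$
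and
$$\Theta\hat\sigma=|\zeta|^2\jb{\zeta}^2\hat G-2\ii\kappa\zeta_1\hat g',\qquad\Theta\hat\theta=2\ii\kappa\zeta_1\jb{\zeta}^2\hat G+(2\rho^2+|\zeta|^2)\hat g'.$$
Since $3\kappa^2<1$, these formulae express $\nabla\sigma$, $\nabla^2\sigma$ and $\nabla^2\theta$ as Mikhlin multipliers applied to $\nabla G$, $\nabla^2G$ and $g'$, so that they lie in $L$. Choosing the constants of integration so that $\theta(0)=0$, $\nabla\theta(\infty)=0$ and $\sigma(\infty)=G(\infty)/(2\rho^2)$, we obtain a solution with the required symmetry.

Let $v'=(1-\Delta)^{-1}((1-\tau)f)$ and $v=\tau'v'$, where $\tau'\in C_0^\infty$ is radial and equals $1$ on $\supp(1-\tau)$. Define $Pf=(\sigma,\theta,v)$. It follows from \eqref{Lform} that
\begin{align*}
\KK f={}&2A_0\big((a_0-\kappa e_1)\cdot\nabla\theta+(|A_0|^2-\rho^2)\sigma\big)-2\ii A_0(a_0-\kappa e_1)\cdot\nabla\sigma\\
&-2\nabla_{a_0}A_0\cdot\nabla(\sigma+\ii\theta)+\big(\LL_0v-(1-\tau)f\big).
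\end{align*}
The last of these four terms has fixed compact support and involves only $v'$ and $\nabla v'$.

For a bounded sequence in $\YY$, the functions $\sigma$, $\nabla\sigma$, $\nabla\theta$, $v'$, $\nabla v'$ are uniformly bounded and converge locally uniformly along a subsequence. The last three terms then converge in $L$, because $a_0-\kappa e_1$ vanishes at infinity and $\nabla_{a_0}A_0\in L$. The first term is a sum of expressions $A_0\beta h$, where $h$ is bounded in $\DD$ and $\beta\in\DD$ is fixed with $\beta(\infty)=0$. By Lemma \ref{basic}(i), $\beta$ is the limit in $\DD$ of compactly supported functions, for which $A_0\beta h$ converges in $L$. Hence $\KK$ is compact.

Finally let $j=2$ and $f\in L_2$, so that $\sigma(\infty)=0$. The estimates for $j=1$ and Lemma \ref{basic}(i) bound $\sigma$, $\nabla\sigma$ and $\nabla\theta$ in $L^4$ by $\|f\|_{L_1}$. Their coefficients in $\KK f$ are $O(\jb{X}^{-2})$, whence $\|\KK f\|_{L_2}\lesssim\|f\|_{L_1}$.
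\end{proof}

\begin{lemma}\label{onto}
The operator $\LL:\XX\to\YY$ is surjective.
\end{lemma}

\begin{proof}
The range of $\LL$ contains that of $I+\KK$, which is closed and has finite codimension, and is therefore itself closed. Let $\ell\in\YY^\ast$ annihilate it; we show that $\ell=0$.

For symmetric $h\in\DD$ put $\sigma_h=(1-\Delta)^{-1}\big(\tau h/(2|A_0|^2)\big)$. Since $\nabla\sigma_h,\nabla^2\sigma_h\in L$, formula \eqref{Lform} shows that
\begin{equation}\label{amp}
\LL(\sigma_h,0,0)-A_0h\in L.
\end{equation}
It is thus enough to show that $\ell$ vanishes on the symmetric functions in $L$.

On these functions $\ell$ is bounded in the norm of $L_1$; for $j=2$ this follows from $\ell(f)=-\ell(\KK f)$ and Lemma \ref{param}. Hence $\ell(f)=\re\int f\bar\varphi$ for a symmetric $\varphi$ with $\jb{X}^{-1}\varphi\in L^{4/3}$. Testing with $\LL(0,0,v)$, $v\in C_0^\infty$, gives $\LL_0\varphi=0$. By interior estimates $\jb{X}^{-1}\varphi$ is bounded, and so lies in $L^2$. Hypothesis (H3) now yields $\varphi=0$ if $j=2$ and $\varphi=t\partial_2A_0$ with $t\in\R$ if $j=1$.

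In the latter case we vary the wave number. One has
$$\LL(0,X_1,0)=-2\ii\partial_1A_0\in-A_0h+L,$$
where $h$ is the symmetric part of $-2a_0\cdot e_1$. By \eqref{amp}, the function $f=\LL(\sigma_h,X_1,0)$ lies in $L$. The functions $A_0\sigma_h$, $\partial_2A_0$ and their gradients are $O(\jb{X}^{-1})$, so that the boundary terms in Green's formula vanish at infinity and $\LL_0(A_0\sigma_h)$ does not contribute to $\ell(f)$. Therefore
$$0=\ell(f)=2t\lim_{R\to\infty}\int_{|X|<R}\im(\partial_1A_0\,\overline{\partial_2A_0})=-t\lim_{R\to\infty}\oint_{|X|=R}|A_0|^2\dd(\arg A_0)=-2\pi d\,t,$$
and $t=0$ by (H2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\|p\|\leq1$ define $A$ by \eqref{ansatz} and put $a=a_0+\nabla\theta$. Since $\nabla_aA=\ee^{\ii\theta}\nabla_{a_0}B$, inequality \eqref{pair} holds with a constant $M$ depending only upon $A_0$ and $a_0$. By (H4),
$$\ee^{-\ii\theta}\RR(A)=A_0(1+\sigma)h+hv+\ee^{-\ii\theta}g$$
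has norm $O(\delta)$ in $\YY$. Equation \eqref{Feq} therefore takes the form $\LL p=\mathcal{Q}(p)$, where
$$\mathcal{Q}(p)=\LL p-\FF(p)+\ee^{-\ii\theta}\RR(A),\qquad\|\mathcal{Q}(p)\|_\YY\leq C_1(\|p\|^2+\delta).$$
By Lemma \ref{onto} and the open mapping theorem, each $f\in\YY$ has a preimage under $\LL$ of norm at most $C_2\|f\|_\YY$.

Let $\mathcal{U}$ be the closed ball of radius $r=2C_1C_2\delta$ in $\XX$, with $\delta$ so small that $r^2\leq\delta\leq1$. For $p\in\mathcal{U}$ the set
$$\Gamma(p)=\{p'\in\mathcal{U}:\LL p'=\mathcal{Q}(p)\}$$
is convex and not empty. We give $\mathcal{U}$ the topology of locally uniform convergence of $p$ and $\nabla p$. It is compact by the Arzel\`a--Ascoli theorem and weak lower semicontinuity of the norm; the condition $\nabla\theta(\infty)=0$ is preserved because of Lemma \ref{basic}(i).

The graph of $\Gamma$ is closed. Indeed, $\RR$ is continuous by (H4), and second derivatives enter $\FF$ and $\LL$ linearly, with coefficients which converge locally uniformly, so that one can pass to the limit in the sense of distributions. The Kakutani--Fan--Glicksberg theorem \cite{Gl} states that a mapping of a compact convex subset of a locally convex Hausdorff space into its non-empty convex subsets has a fixed point if its graph is closed. A fixed point $p\in\Gamma(p)$ solves \eqref{Feq}.
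\end{proof}

\section{Hydroelastic waves}\label{hydro}

We first flatten the fluid domain. Choose a smooth function $\omega(z)$ which equals $1$ near $z=0$ and vanishes for $z\leq-1$, and write
$$\tilde\eta=\omega(z)\eta(x),\qquad\Phi(x,z)=\phi(x,z+\tilde\eta),\qquad V=(V',V_3)=\nabla_{x,z}\Phi.$$
Equations \eqref{g1} and \eqref{g3} become
\begin{equation}\label{flat}
\dv(V+F)=0\quad(z<0),\qquad V_3+F_3=0\quad(z=0),
\end{equation}
where
$$F=(F',F_3)=\begin{pmatrix}\tilde\eta_zI&-\nabla_x\tilde\eta\\[1mm]-\nabla_x\tilde\eta^{\mathrm T}&\dfrac{|\nabla_x\tilde\eta|^2-\tilde\eta_z}{1+\tilde\eta_z}\end{pmatrix}(V-ce_1)$$
vanishes for $z\leq-1$. For given $F$ the solution of \eqref{flat} is
$$\hat\Phi(\xi,z)=\int_{-1}^0\big(\mathcal{G}\,\ii\xi\cdot\hat F'-\mathcal{G}_{z'}\hat F_3\big)\dd z',\qquad\mathcal{G}=\frac{\ee^{-|\xi||z-z'|}+\ee^{|\xi|(z+z')}}{2|\xi|},$$
and differentiation gives
\begin{equation}\label{Teq}
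V=\TT F:=-F_3e_3+\int_{-1}^0T(D;z,z')F(z')\dd z'.
\end{equation}
The entries of $T(\xi;z,z')$ are linear combinations of
\begin{equation}\label{entries}
b(\xi)\ee^{-|\xi||z-z'|},\qquad\mathrm{sgn}(z-z')\,b(\xi)\ee^{-|\xi||z-z'|},\qquad b(\xi)\ee^{|\xi|(z+z')},
\end{equation}
where $b$ is homogeneous of degree \emph{one} and smooth away from the origin.

Let $\Delta_l$, $l\geq0$, be the inhomogeneous Littlewood--Paley projections in $x$. For a weight $w$ and $s>0$ define
$$\|f\|_{s,w}=\sum_{l\geq0}2^{ls}\sup|w\,\Delta_lf|.$$
If $f$ depends upon $z$, the functions $\Delta_lf$ are required to be continuous and the supremum is taken over $\R^2\times[-1,0]$. We use the weights
$$1,\qquad\jb{\cdot}^{-1/2},\qquad w_x=\jb{\cdot-x}^{-8}\quad(x\in\R^2).$$
For $w=1$ the norm is denoted by $\|\cdot\|_s$ and the space by $\BB^s$. Since $\Delta_l(\Delta_{l'}f\,\Delta_{l''}g)=0$ unless $l\leq\max(l',l'')+3$, one has
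\begin{equation}\label{prod}
\|fg\|_{s,w}\lesssim\|f\|_s\|g\|_{s,w}.
\end{equation}

We also need cut-off functions. Let $\chi$, $\chi_1$ be smooth, even in $\xi_2$, with values in $[0,1]$ and supports in $\{|\xi-k_0e_1|<\delta_1\}$. We require that $\chi=1$ near $k_0e_1$ and $\chi_1=1$ near $\supp\chi$. The radius $\delta_1<k_0/4$ is fixed in Section \ref{verify}. For $c$ near $c_0$ the symbol
$$m^\sharp(\xi)=\frac{1-\chi(\xi)-\chi(-\xi)}{m_c(\xi)}$$
is smooth away from the origin and of order $-4$ at infinity. Finally, let $\chi_0\in C_0^\infty(\{|\xi|<k_0/2\})$ equal $1$ near the origin.

The next lemma isolates the long-range part of the problem. We write $\|f\|_{L^\eps}$ for the $L$-norm of $f$ as a function of $X=\eps\Lambda x$, where $0<\eps\leq1$. Translation by $x'$ has norm $O(\jb{x'}^2)$ on $L^\eps$. All constants below are independent of $\eps$, of $c$ near $c_0$, and of the centre of $w_x$.

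\begin{lemma}\label{split}
Each of the operators $\TT:\BB^5\to\BB^5$ and $m^\sharp(D):\BB^2\to\BB^6$ is a sum $T_\mathrm{s}+T_\mathrm{l}$ with the following properties.
\begin{itemize}
\item[(i)] The operator $T_\mathrm{s}$ is bounded for all three types of weight.
\item[(ii)] The operator $T_\mathrm{l}$ is bounded for the weights $1$ and $\jb{\cdot}^{-1/2}$, and its symbol vanishes at $\xi=0$ and for $|\xi|\geq k_0/2$.
\item[(iii)] For bounded $f$ and each $s$,
$$\big\|\,x\mapsto\|T_\mathrm{l}f\|_{s,w_x}\big\|_{L^\eps}\lesssim\sup_z\|\nabla\chi_0(D)f(\cdot,z)\|_{L^\eps}.$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $\chi_{00}$ be a cut-off which equals $1$ near the origin and is supported where $\chi_0=1$. Define $T_\mathrm{l}$ by the symbols $\chi_{00}T$ and $\chi_{00}(m^\sharp-1)$ respectively.

The symbol of $T_\mathrm{s}$ is smooth. Its $l$th dyadic piece has a kernel whose integral against $\jb{x}^8$ is $O(2^l\ee^{-c'2^l|z-z'|})$, for some $c'>0$, in the first case and $O(2^{-4l})$ in the second. This proves (i).

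The symbols $b$ of $T_\mathrm{l}$ have compact support and satisfy $|\partial^\alpha b|\lesssim|\xi|^{1-|\alpha|}$. Their kernels are therefore $O(\jb{x}^{-3})$, which proves (ii).

For such a symbol
$$b(D)f=\sum_{l=1}^2b_l(D)\,\partial_l\chi_0(D)f,\qquad b_l=-\ii\xi_lb/|\xi|^2.$$
This identity is valid when $\nabla\chi_0(D)f\in L^\eps$, because $b(D)$ annihilates constants and $\chi_0(D)f$ differs from a constant by an $L^4$ function. The $b_l$ are Mikhlin symbols, and the Mikhlin bounds are invariant under dilations, so that $\|b(D)f\|_{L^\eps}\lesssim\|\nabla\chi_0(D)f\|_{L^\eps}$ by Lemma \ref{basic}(ii). Since $b(D)f$ has spectrum in a fixed compact set,
$$\|b(D)f\|_{s,w_x}\lesssim\int\jb{x'}^{-8}|b(D)f|(x+x')\dd x',$$
and Minkowski's inequality yields (iii) for $m^\sharp$.

To deal with the supremum over $z$ for $\TT$, expand the exponentials in \eqref{entries}. This represents each entry of $\chi_{00}T$ as $\sum_n\gamma_n(z,z')b^{(n)}(\xi)$, where $|\gamma_n|\leq1$ and the $b^{(n)}$ are symbols of the above kind with summable bounds. The estimate is then applied term by term.
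\end{proof}

For small $\eta\in\BB^6$ equation \eqref{Teq} has a unique solution $V(\eta)\in\BB^5$, which is a convergent power series in $\eta$. The formula \eqref{Teq} extends it to all $z<0$ as a gradient which satisfies \eqref{flat}; these identities pass from smooth, compactly supported $F$ to bounded $F\in\BB^5$ by approximation. It tends to zero uniformly as $z\to-\infty$, since the kernel of $T$ has $L^1$-norm $O(1/|z|)$. The equations also express $V_z$ in terms of horizontal derivatives, so that $\phi$ is a classical solution of \eqref{g1}--\eqref{g3}.

The linear part $V^{(1)}$ of $V(\eta)$ is the gradient of $-c|D|^{-1}\ee^{z|D|}\eta_{x_1}$. Hence \eqref{g4} is equivalent to
\begin{equation}\label{single}
m_c(D)\eta=N(\eta),
\end{equation}
where
$$N(\eta)=\Big[c(V_1-V_1^{(1)})-cV_3\eta_{x_1}-\tfrac12|V'-V_3\nabla\eta|^2-\tfrac12V_3^2\Big]_{z=0}-U(\eta)+\Delta^2\eta$$
is a power series from $\BB^6$ to $\BB^2$ which begins with quadratic terms.

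We now eliminate the frequencies away from $\pm k_0e_1$, following the strategy used for solitary waves in \cite{BGW}. For small $u\in C_\mathrm{b}$ let $\EE(u)\in\BB^6$ be the small solution of
\begin{equation}\label{Edef}
\eta=2\re\chi_1(D)u+m^\sharp(D)N(\eta),
\end{equation}
which is again a convergent power series, and define
$$\NN(u)=\chi(D)N(\EE(u)).$$

\begin{proposition}\label{red}\hspace{1cm}
\begin{itemize}
\item[(i)] If $\supp\hat u\subset\supp\chi$ and $m_c(D)u=\NN(u)$, then $\eta=\EE(u)$ solves \eqref{single}.
\item[(ii)] The power series for $\NN$ has no linear or quadratic terms.
\item[(iii)] The mappings $\EE$ and $\NN$ commute with translations and with $S_1$ and $S_2$. On a small ball in $C_\mathrm{b}$ they are continuous with respect to locally uniform convergence.
\end{itemize}
\end{proposition}

\begin{proof}
Part (i) follows by applying $m_c(D)$ to \eqref{Edef}. The quadratic part of $N(\EE(u))$ has its spectrum within distance $2\delta_1$ of $0$ and $\pm2k_0e_1$, and is thus annihilated by $\chi(D)$.

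The symmetries are inherited from \eqref{g1}--\eqref{g4}, with $\phi$ changing sign under $x_1\mapsto-x_1$. By \eqref{prod} and Lemma \ref{split}, the power series are Lipschitz continuous in the norms with weight $\jb{\cdot}^{-1/2}$, and a bounded, locally uniformly convergent sequence converges in the weighted supremum norm.
\end{proof}

The following comparison with plane waves is the key estimate. For a vector field $q$ on $\R^2$ with $|q|\geq k_0/2$ define
\begin{equation}\label{osc}
u^x(x')=u(x)\ee^{\ii q(x)\cdot(x'-x)},\qquad d_u(x)=\int\jb{x'}^{-8}|u-u^x|(x+x')\dd x'.
\end{equation}

\begin{lemma}\label{compare}
If $\|u\|_\infty\leq r$ and $r$ is sufficiently small, then
\begin{align}
\big\|\,x\mapsto\|\EE(u)-\EE(u^x)\|_{6,w_x}\big\|_{L^\eps}&\lesssim\|d_u\|_{L^\eps},\label{cmp1}\\
\big\|\,x\mapsto\big(\NN(u)-\NN(u^x)\big)(x)\big\|_{L^\eps}&\lesssim r^2\|d_u\|_{L^\eps},\label{cmp2}
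\end{align}
uniformly in $\eps$ and $q$.
\end{lemma}

\begin{proof}
Consider families $\mathbf f=(f,(f^x)_{x\in\R^2})$ in $\BB^s$ such that $f^x(x')$ is a $2\pi$-periodic function of $q(x)\cdot x'$ (which may also depend upon $z$). For $\lambda>0$ they form a Banach space with norm
$$\|\mathbf f\|=\|f\|_s+\sup_x\|f^x\|_s+\lambda\big\|\,x\mapsto\|f-f^x\|_{s,w_x}\big\|_{L^\eps};$$
the last term is understood as an infimum over measurable majorants. We claim that the operations used to construct $\EE$ and $\NN$, acting componentwise, are bounded on these spaces uniformly in $\lambda$, $\eps$ and $q$.

For products this follows from \eqref{prod} and the identity $fg-f^xg^x=(f-f^x)g+f^x(g-g^x)$. It is clear for horizontal derivatives, $\chi(D)$, evaluation at $z=0$ and multiplication by $\omega$ and $\omega'$.

It remains to consider the two operators in Lemma \ref{split}. The spectrum of $f^x$ lies in $\Z q(x)$, so that $T_\mathrm{l}f^x=0$ and $\nabla\chi_0(D)f^x=0$. Consequently
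$$(T_\mathrm{s}+T_\mathrm{l})(f-f^x)=T_\mathrm{s}(f-f^x)+T_\mathrm{l}f$$
and
$$|\nabla\chi_0(D)f(x)|=|\nabla\chi_0(D)(f-f^x)(x)|\lesssim\|f-f^x\|_{s,w_x}.$$
The claim now follows from Lemma \ref{split}.

The power series for $\EE$ and $\NN$ therefore converge in a ball of fixed radius in these spaces, and their components are the original power series. We may suppose that $0<\|d_u\|_{L^\eps}<\infty$ and choose $\lambda=r/\|d_u\|_{L^\eps}$. The family $(\chi_1(D)u,(\chi_1(D)u^x)_x)$ then has norm $O(r)$. Its images under $\EE$ and $\NN$ have norms $O(r)$ and $O(r^3)$, the latter by Proposition \ref{red}(ii). Dividing by $\lambda$ gives \eqref{cmp1} and \eqref{cmp2}.
\end{proof}

\section{Application of the persistence theorem to hydroelastic waves}\label{appl}

\subsection{Plane waves}

\begin{lemma}\label{plane}
There are smooth real functions $E$ and $\gamma$ such that
$$\EE(u)(x)=E(u(x),\xi,c),\qquad\NN(u)=\gamma(|b|^2,\xi,c)|b|^2u$$
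for $u=b\ee^{\ii\xi\cdot x}$ with $b\in\C$ small and $(\xi,c)$ near $(k_0e_1,c_0)$. Furthermore $E(\bar b,\xi,c)=E(b,\xi,c)$ and
$$\gamma(0,k_0e_1,c_0)=-\frac{k_0^2}{33}.$$
\end{lemma}

\begin{proof}
On $2\pi$-periodic functions of $\xi\cdot x$ our operators are multipliers on the circle which depend smoothly upon $(\xi,c)$. Hence $\EE(u)$ and $\NN(u)$ are analytic in $(b,\bar b)$ and smooth in $(\xi,c)$. Translation invariance gives the stated forms, since $\chi(D)$ retains only the first harmonic and $\NN$ begins with cubic terms. The reflection $S_1S_2$ shows that $\gamma$ is real and that $E$ is invariant under conjugation.

The value of $\gamma$ comes from the Stokes expansion; its sign is that found in \cite{GP,MW}. Take $\xi=k_0e_1$, $c=c_0$ and $b>0$, and write $t=k_0x_1$, $\alpha=2b$. Then
$$\eta=\alpha\cos t+\beta\cos2t+O(\alpha^3),\qquad\beta=O(\alpha^2),$$
where the first harmonic is exact and the mean is $O(\alpha^3)$ because the quadratic terms in \eqref{g4} have zero mean. The stream function
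$$c\big(-y+a_1\ee^{k_0y}\cos t+a_2\ee^{2k_0y}\cos2t+\cdots\big)$$
is constant on the surface if, to the relevant orders,
$$a_1=\alpha\big(1-\tfrac32k_0\beta+\tfrac18k_0^2\alpha^2\big),\qquad a_2=\beta-\tfrac12k_0\alpha^2.$$
Retaining the first harmonic to third order and the second to second order, one finds that
\begin{align*}
-c\phi_{x_1}+\tfrac12|\nabla\phi|^2&=-c^2k_0\big(\alpha-k_0\alpha\beta-\tfrac12k_0^2\alpha^3\big)\cos t-c^2k_0\big(2\beta-\tfrac12k_0\alpha^2\big)\cos2t,\\
U(\eta)&=\big(k_0^4\alpha-\tfrac54k_0^6\alpha^3\big)\cos t+16k_0^4\beta\cos2t.
\end{align*}
The second line uses $U=\eta''''-\frac52(\eta'^2\eta'')''+\frac52(\eta'\eta''^2)'+O(\eta^5)$.

Since $k_0^4=\frac13$ and $c^2k_0=\frac43$, the second harmonic of \eqref{g4} gives $\beta=-\frac2{11}k_0\alpha^2$. The cubic coefficient of $\cos t$ in \eqref{g4} is therefore
$$\Big(\frac43\Big(\frac12-\frac2{11}\Big)-\frac5{12}\Big)k_0^2\alpha^3=\frac{k_0^2}{132}\alpha^3.$$
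It follows that $\NN(u)=-\frac1{264}k_0^2(2b)^3\ee^{\ii t}+O(b^5)=-\frac1{33}k_0^2b^3\ee^{\ii t}+O(b^5)$.
\end{proof}

\subsection{Selection of the defects}\label{selection}

We use two solutions $Q$ of the equation
\begin{equation}\label{TW}
-\Delta Q-\ii\upsilon\,\partial_1Q-(1-|Q|^2)Q=0.
\end{equation}
The following results about them are known.
\begin{itemize}
\item[(a)] For $\upsilon=0$ there is the vortex $Q=f(|X|)(X_2+\ii X_1)/|X|$. Here $f$ increases from $0$ to $1$, with $1-f=O(|X|^{-2})$ and $f'=O(|X|^{-3})$ (Herv\'e \& Herv\'e \cite{HH}).
\item[(b)] For each sufficiently small $\upsilon>0$ there is a solution $Q$ of finite energy which is invariant under $S_1$ and $S_2$. It is uniformly close to the product of two vortices of opposite degree, separated by a distance asymptotic to $2/\upsilon$ (Chiron \& Pacherie \cite{CP1}). It satisfies
$$Q-1=O(|X|^{-1}),\qquad|\nabla Q|+\big|1-|Q|^2\big|=O(|X|^{-2}),\qquad\nabla|Q|=O(|X|^{-3})$$
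(Gravejat \cite{Gr}).
\item[(c)] Consider the functions $\varphi$ with
\begin{equation}\label{energy}
\int|\nabla\varphi|^2+\big|1-|Q|^2\big||\varphi|^2+(\re\bar Q\varphi)^2<\infty.
\end{equation}
In case (a) the second variation of the energy is non-negative on this space and vanishes only on the real span of $\partial_1Q$, $\partial_2Q$ (del Pino, Felmer \& Kowalczyk \cite{dPFK}). In case (b) the kernel of the linearisation of \eqref{TW} in this space is the real span of $\partial_1Q$, $\partial_2Q$ (Chiron \& Pacherie \cite{CP2}).
\end{itemize}

In case (a) we take $j=1$ and $A_0=Q$. In case (b) we take $j=2$ and
$$A_0(X)=\rho\,\ee^{\ii\kappa X_1}Q(\rho X),\qquad\upsilon=2\kappa/\rho,$$
which solves \eqref{GL}. Negative values of $\kappa$ are obtained by complex conjugation. These are the envelopes in Theorems \ref{disloc} and \ref{dark}.

\begin{proposition}\label{H123}
Both choices of $A_0$ satisfy (H1)--(H3).
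\end{proposition}

\begin{proof}
Let $a_0$ be a smooth vector field which equals $\nabla\arg A_0$ outside a disc, so that $|\nabla_{a_0}A_0|=|\nabla|A_0||$ there. In case (a), hypotheses (H1) and (H2) are immediate, with $d=-1$. In case (b) it only remains to check that $\nabla a_0\in L_2$. The phase $\vartheta=\arg Q=O(|X|^{-1})$ satisfies
$$\dv(|Q|^2\nabla\vartheta)=-\tfrac12\upsilon\,\partial_1|Q|^2,$$
so that $\Delta\vartheta=O(|X|^{-3})$. Interior estimates bound the $L^4$-norm of $\nabla^2\vartheta$ on $\{R<|X|<2R\}$ by a multiple of $R^{-5/2}$, which suffices.

Turning to (H3), let $\varphi$ solve the linearisation of \eqref{TW}, with $\jb{X}^{-1}\varphi\in L^2$. Put $\varphi_R=\tau_R\varphi$, where $\tau_R=1-\tau(\cdot/R)$. Testing the equation with $\tau_R^2\varphi$ gives
$$\int|\nabla\varphi_R|^2-\upsilon\re(\ii\bar\varphi_R\partial_1\varphi_R)+2(\re\bar Q\varphi_R)^2-(1-|Q|^2)|\varphi_R|^2=\int|\nabla\tau_R|^2|\varphi|^2.$$
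The right-hand side tends to zero as $R\to\infty$, and $(1-|Q|^2)|\varphi|^2$ is integrable.

In case (a) it follows that \eqref{energy} holds and that the second variation vanishes at $\varphi$. In case (b) the term containing $\upsilon$ is at most $2\upsilon\|\re\varphi_R\|_{L^2}\|\nabla\varphi_R\|_{L^2}$ in absolute value, and $\re\varphi_R-\re\bar Q\varphi_R$ is bounded in $L^2$. For small $\upsilon$ this term can be absorbed, and \eqref{energy} again holds.

By (c), $\varphi$ is a combination of $\partial_1Q$ and $\partial_2Q$. The first of these functions changes sign under $S_1$, and in case (b) the second changes sign under $S_2$.
\end{proof}

\subsection{Verification of hypothesis (H4)}\label{verify}

Using \eqref{scaling}, write
$$u(x)=b_0\eps A(X)\ee^{\ii k_0x_1},\qquad\NN_\eps(A)(X)=\frac{\ee^{-\ii k_0x_1}}{b_0\eps^3}\NN(u)(x).$$
The equation $m_c(D)u=\NN(u)$ has, in the new variables, the symbol $\eps^{-2}m_c(k_0e_1+\eps\Lambda\zeta)$ on its left-hand side. Since
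$$m_{c_0}(k_0e_1+\xi)=6k_0^2\xi_1^2+4k_0^2\xi_2^2+O(|\xi|^3),$$
this symbol equals $|\zeta|^2-1+r_\eps(\zeta)$, where $|\partial^\alpha r_\eps|\lesssim\eps\jb{\zeta}^{3-|\alpha|}$ on the support of $\chi_\eps(\zeta)=\chi_1(k_0e_1+\eps\Lambda\zeta)$. We fix $\delta_1$ so small that $|\chi_\eps r_\eps|\leq\frac14\jb{\zeta}^2$ for all small $\eps$, and set
$$\mu_\eps=|\zeta|^2-1+\chi_\eps r_\eps,\qquad B_\eps=\frac{\jb{\zeta}^2}{\mu_\eps+2}.$$

The spectrum of $\NN_\eps(A)$ lies in the rescaled support of $\chi$, and $\mu_\eps$ does not vanish outside this set. A small bounded solution $u$ arising from
$$\mu_\eps(D)A=\NN_\eps(A)$$
therefore satisfies the hypotheses of Proposition \ref{red}(i). Adding $2A$ to both sides of this equation and applying $B_\eps(D)$, we find that it is equivalent to \eqref{pert} with
$$\RR(A)=B_\eps(D)\big(2A+\NN_\eps(A)\big)-2A+|A|^2A.$$

\begin{lemma}\label{H4}
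For each $M$ and all sufficiently small $\eps$ the operator $\RR$ satisfies (H4) with $\delta=O(\eps|\log\eps|)$.
\end{lemma}

\begin{proof}
The symbol $B_\eps-1$ is real, even in $\zeta_2$ and supported where $|\zeta|\lesssim\eps^{-1}$, and it satisfies
\begin{equation}\label{Bsym}
|\partial^\alpha(B_\eps-1)|\lesssim\eps\jb{\zeta}^{1-|\alpha|}.
\end{equation}
The symmetry and continuity of $\RR$ thus follow from Proposition \ref{red}(iii).

Suppose that \eqref{pair} holds. Integrating the identity
\begin{align*}
&\frac{\mathrm{d}}{\mathrm{d}t}\big(\ee^{-\ii ta(X)\cdot Z}A(X+tZ)\big)\\
&\qquad=\ee^{-\ii ta(X)\cdot Z}\,Z\cdot\big[(\nabla_aA)(X+tZ)+\ii\big(a(X+tZ)-a(X)\big)A(X+tZ)\big]
\end{align*}
over $0<t<1$, we obtain
\begin{equation}\label{taylor}
\|A(\cdot+Z)-\ee^{\ii a\cdot Z}A\|_L\lesssim|Z|\jb{Z}^3\big(\|\nabla_aA\|_L+\|A\|_\infty\|\nabla a\|_L\big).
\end{equation}

Choose $q(x)=k_0e_1+\eps\Lambda a(X)$ in \eqref{osc}. Inequality \eqref{taylor} with $Z=\eps\Lambda x'$ shows that $\|d_u\|_{L^\eps}=O(\eps^2)$. Using \eqref{cmp2} with $r=O(\eps)$ and Lemma \ref{plane}, we find that
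$$\NN_\eps(A)=nA+g_1,\qquad\|g_1\|_L=O(\eps),$$
where
$$n=b_0^2|A|^2\,\gamma\big(b_0^2\eps^2|A|^2,k_0e_1+\eps\Lambda a,c\big).$$
Since $|A|^2$ and $a$ are bounded in $\DD$ and $b_0^2\gamma(0,k_0e_1,c_0)=-1$, one has $\|n+|A|^2\|_\DD=O(\eps)$. By \eqref{Bsym} and Lemma \ref{basic}(ii), $\|B_\eps(D)g_1\|_L=O(\eps)$.

Let $K_\eps$ be the kernel of $B_\eps(D)-I$. It is a sum of $O(|\log\eps|)$ dyadic pieces, and by \eqref{Bsym} each contributes $O(\eps)$ to $\int|Z|\jb{Z}^3|K_\eps(Z)|\dd Z$. The function $A'=(2+n)A$ is bounded, and $\nabla_aA'$ is bounded in $L$. Applying \eqref{taylor} to $A'$, we conclude that
$$g_2:=B_\eps(D)A'-B_\eps(a)A'=\int K_\eps(Z)\big(A'(\cdot-Z)-\ee^{-\ii a\cdot Z}A'\big)\dd Z$$
has norm $O(\eps|\log\eps|)$ in $L$. Altogether $\RR(A)=hA+g$ with
$$h=(B_\eps(a)-1)(2+n)+n+|A|^2,\qquad g=B_\eps(D)g_1+g_2.$$
The function $h$ is real, and $\|h\|_\DD=O(\eps)$ by \eqref{Bsym}.
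\end{proof}

\subsection{The far field}

\begin{proof}[Proof of Theorems \ref{disloc} and \ref{dark}]
Proposition \ref{H123}, Lemma \ref{H4} and Theorem \ref{main} provide a symmetric solution $A$ of the form \eqref{ansatz} with $\|p\|=O(\eps|\log\eps|)$. By Proposition \ref{red}, $\eta=\EE(u)$ solves \eqref{g1}--\eqref{g4} and has the stated parity. Equation \eqref{Edef} gives $\eta=2\re u+O(\eps^2)$, which implies \eqref{env}.

Now fix $\eps$, take $a=a_0+\nabla\theta$ and define $q$ as in Lemma \ref{H4}. Since $\theta$ is odd in $X_1$, one has $\partial_2\theta(\infty)=0$. Set
$$k=k_0+\frac{\eps(\kappa+\partial_1\theta(\infty))}{\sqrt6\,k_0},\qquad b_\star=b_0\eps\rho\,(1+\sigma(\infty)).$$
Lemma \ref{basic}(i) and (H1) show that
\begin{equation}\label{far}
\big||u|-b_\star\big|+|q-ke_1|+|\nabla u-\ii qu|=O(|x|^{1/2-j}).
\end{equation}
The function $u$ is smooth because its spectrum is compact. Hence $\Psi=\arg u$ is defined and smooth outside a disc, and
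$$\nabla\Psi=ke_1+O(|x|^{1/2-j}).$$
The winding number of $\Psi$ is that of $A_0$, since $\theta$ is single-valued and $\sigma$, $v$ are small.

By \eqref{far}, a suitable sequence of translates of $u$ converges locally uniformly to a plane wave with modulus $b_\star$ and wave vector $ke_1$. This plane wave solves $m_c(D)u=\NN(u)$ by Proposition \ref{red}(iii). Consequently $\eta_\star(kx_1)$, where
$$\eta_\star(t)=E(b_\star\ee^{\ii t},ke_1,c),$$
is a Stokes wave with speed $c$.

According to \eqref{cmp1}, for each $x$ there is a point $x'$ with $|x'-x|\leq1$ and $\|\eta-\EE(u^{x'})\|_{6,w_{x'}}=O(|x|^{-j})$. In particular
$$\eta(x)=E(u^{x'}(x),q(x'),c)+O(|x|^{-j}).$$
Estimate \eqref{far} shows that $u^{x'}(x)-b_\star\ee^{\ii\Psi(x)}$ and $q(x')-ke_1$ are $O(|x|^{1/2-j})$, so that
$$\eta(x)=\eta_\star(\Psi(x))+O(|x|^{1/2-j}).$$
For $j=1$ this proves Theorem \ref{disloc}.

For $j=2$ one has $\nabla\theta=O(|X|^{-3/2})$. The function $\theta$ therefore converges at infinity with rate $|X|^{-1/2}$, and its limit is zero because it is odd in $X_1$. Since $\arg Q=O(|X|^{-1})$ and $v=O(|X|^{-2})$, it follows that $\Psi=kx_1+O(|x|^{-1/2})$, which proves Theorem \ref{dark}.
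\end{proof}

\end{document}
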